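\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Mass equidistribution at the Planck scale for ${\rm PGL}(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact quotient of ${\rm PGL}_n(\mathbb{R})/{\rm PO}(n)$, $n\geq 3$, attached to a maximal order in a suitable division algebra. We show that almost all Hecke-Maa{\ss} forms $F$ on $X$ equidistribute in almost all balls of radius $r$ as soon as $r\lambda_F^{1/2}\to\infty$, and that for some $s>2$ their $L^s$-norms are bounded outside a set of arbitrarily small density. Both conclusions hold for all forms whose Hecke eigenvalues satisfy a lower bound of Chebyshev type.
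\end{abstract}

\maketitle

\section{Introduction}

An eigenfunction $F$ with large Laplace eigenvalue $\lambda_F$ on a locally symmetric space oscillates with wavelength $\lambda_F^{-1/2}$, the Planck scale. The Quantum Unique Ergodicity conjecture of Rudnick and Sarnak \cite{RS} predicts that $|F|^2$ becomes equidistributed on fixed sets. The random wave model predicts much more: the mass should be evenly spread at every scale above the wavelength, and $F$ should rarely be large.

In higher rank the size of $F$ has mainly been studied through the sup-norm problem. Following Iwaniec and Sarnak \cite{IS}, Blomer and Maga \cite{BM1,BM2} saved a small power of $\lambda_F$ over the local bound for ${\rm PGL}(4)$ and ${\rm PGL}(n)$, and Marshall \cite{Ma1} did so for most quasi-split groups. These bounds remain a large power of $\lambda_F$ away from the expected truth. The local $L^s$-bounds \cite{Ma2} are also positive powers of $\lambda_F$ for every $s>2$. Equidistribution on fixed sets is due to Lindenstrauss \cite{Li} for compact arithmetic surfaces, and to Silberman and Venkatesh \cite{SV} for division algebras of prime degree and regular spectral parameters.

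Arithmetic results of optimal strength have so far been confined to ${\rm GL}(2)$, where Watson's formula and simple Fourier expansions are available. Young \cite{Yo} and Humphries \cite{Hu} deduced equidistribution in shrinking balls from the Lindel\"of hypothesis, the latter in almost all balls of radius $\lambda_F^{-1/2+\varepsilon}$. Humphries and Khan \cite{HK} proved this unconditionally for dihedral forms, and Ki \cite{Ki} obtained $\|F\|_4\ll\lambda_F^{\varepsilon}$ on the modular surface. On general negatively curved manifolds, almost all eigenfunctions are known to equidistribute at scales that are small negative powers of $\log \lambda_F$ \cite{Ha,HR}.

In this paper we reach the Planck scale itself, in arbitrary rank. Let $D$ be a central division algebra of degree $n\geq3$ over $\mathbb{Q}$ that splits at $\infty$, and that at each prime either splits or remains a division algebra. Such algebras exist for every $n$, and the conditions are automatic if $n$ is prime. Let $\mathcal{O}$ be a maximal order and put
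$$X=\mathcal{O}^\times\backslash{\rm PGL}_n(\mathbb{R})/{\rm PO}(n),\qquad d=\dim X.$$
We give $X$ volume $1$ and normalize all forms by $\|F\|_2=1$. Let $M_r$ denote the operator of averaging over balls of radius $r$ in the symmetric space.

\begin{theorem}\label{thm1}
Let $(F_j)$ be an orthonormal basis of Hecke-Maa{\ss} forms on $X$, ordered by their Laplace eigenvalues $\lambda_j$.

{\rm (a)} Let $r_j\leq1$ satisfy $r_j\lambda_j^{1/2}\to\infty$. Then along a set of indices of density one,
$$\int_X\bigl|M_{r_j}(|F_j|^2)(x)-1\bigr|\,dx\longrightarrow0.$$

{\rm (b)} There is $s>2$ such that for all $T,V\geq1$,
$$\#\{j:\lambda_j\leq T^2,\ \|F_j\|_s>V\}\ll T^d/V.$$
\end{theorem}

Recall that there are $\asymp T^d$ forms with $\lambda_j\leq T^2$. No factor $\lambda_j^{\varepsilon}$ is lost in either part, and there is no condition on the spectral parameters.

The possible exceptions can be described explicitly. Let $\lambda_F(p)$ be the standard Hecke eigenvalue, normalized so that the Ramanujan conjecture reads $|\lambda_F(p)|\leq n$, and let $c=c(n)>0$ be the constant of Lemma \ref{density}. For $P_0\geq2$ let $\FF(P_0)$ be the set of Hecke-Maa{\ss} forms with
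\begin{equation}\label{H}
\sum_{P<p\leq2P}|\lambda_F(p)|^2\geq\frac{P}{(\log P)^2}\quad\text{for all powers of two }P\in[P_0,\lambda_F^{c}].
\end{equation}

\begin{theorem}\label{thm2}
There are $s>2$ and $\delta>0$ such that every $F\in\FF(P_0)$ satisfies
\begin{equation}\label{Ls}
\|F\|_s^s\ll P_0
\end{equation}
and, uniformly in $\lambda_F^{-1/2}\leq r\leq1$,
\begin{equation}\label{planck}
\bigl\|M_r(|F|^2)-1\bigr\|_1\ll P_0\,(r\lambda_F^{1/2})^{-\delta}+o(1),
\end{equation}
where $o(1)$ tends to $0$ as $\lambda_F\to\infty$ with $P_0$ fixed.
\end{theorem}

By H\"older's inequality, \eqref{Ls} also gives $\|F\|_1\asymp_{P_0}1$. The Riemann hypothesis for $L(s,F\times\bar F)$ and the Ramanujan conjecture for $F$ would give \eqref{H} with $P_0\ll(\log\lambda_F)^5$.

These results fall short of what one would like in three respects. We cannot remove \eqref{H}: the usual remedy of passing to higher Hecke operators would require a large sieve inequality for adjoint lifts. The method does not apply to ${\rm SL}_n(\mathbb{Z})$, whose spectrum contains non-generic representations. Finally, $s$ is very close to $2$, so nothing new follows for the sup-norm.

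\section{Methods and ingredients}

The proof has an arithmetic half and an analytic half, which we first describe informally.

The arithmetic half shows that a Hecke eigenfunction, observed at any resolution $1/R$, has mass $O(R^{-\delta})$ on \emph{every} set of volume $R^{-\eta}$. For small tubes, bounds of this kind go back to \cite{BL,SV}. A general set has no geometry to exploit, so we apply the amplifier to the absolute value $f$ of the eigenfunction, which satisfies $T_pf\geq|\lambda_F(p)|f$. By \eqref{H}, the large values of $f$ correlate with representations whose Hecke eigenvalues are abnormally biased. The large sieve shows, as in Linnik's problem \cite{DK}, that there are very few of these. It follows that the Hecke neighbours of the large values fill essentially the \emph{same} set for all primes $q$. A point of this set therefore carries a distinguished line modulo each $q$, and these lines are preserved along long Hecke paths. The paths thus generate subalgebras of $D$ that are reducible modulo too many primes. The passage from congruences to equalities in this last step is familiar from \cite{BG}.

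The analytic half decomposes $F$ into wave packets. Their intensities are transported along geodesics. Hence, by velocity averaging \cite{GLPS}, $|F|^2$ hardly fluctuates at a given scale, provided the intensities are not concentrated. Close to the Planck scale the arithmetic input alone would lose a factor $\lambda_F^{\varepsilon}$. Here we use a consequence of refined decoupling \cite{GIOW} due to Carbery, Iliopoulou and Wang \cite{CIW}: a wave that is spread out at a coarse scale cannot concentrate at finer scales. Alternating the two principles, we bound the concentration of packets with given angular resolution in terms of packets with much finer resolution. This recursion contracts, which removes the $\varepsilon$.

\section{General set-up}

Put $G={\rm PGL}_n(\mathbb{R})$, $K={\rm PO}(n)$, $\Gamma=\mathcal{O}^\times/\{\pm1\}$ and $\XX=\Gamma\backslash G$. This is a compact connected manifold, which we equip with its invariant probability measure. Implied constants may depend on $D$, and $x_+=\max(x,0)$.

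The inner product ${\rm tr}(YY'^{\top})$ on $\mathfrak{g}=\kk\oplus\pp$ defines a left-invariant metric on $G$. Elements of $\mathfrak g$ act as left-invariant vector fields. We write $\rho(a)$ for right translation by $a\in G$, and $\rho(\kappa)=\int\rho(a)\,d\kappa(a)$ for a measure $\kappa$ on $G$. If $(X_i)$ and $(Z_j)$ are orthonormal bases of $\pp$ and $\kk$, the Casimir operator $\sum X_i^2-\sum Z_j^2$ commutes with $\rho$ and is the Laplacian on $X$.

Let $F$ be a Hecke-Maa{\ss} form with $\lambda_F=T^2$, where we may assume that $T$ is large. By elliptic regularity, its derivatives of order $k$ have $L^2$-norm $O_k(T^k)$ and sup-norm $T^{O_k(1)}$. In particular,
\begin{equation}\label{lip}
\|\rho(a)F-\rho(b)F\|_2\ll T\,{\rm dist}(a,b),
\end{equation}
and for $Y\in\pp$ with $|Y|\leq T$ the formula for the differential of $\exp$ gives
\begin{equation}\label{helm}
\|\nabla_Y\rho(e^{Y/T})F\|_2\ll1,\qquad\|(\Delta_Y+1)\rho(e^{Y/T})F\|_2\ll(1+|Y|)/T.
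\end{equation}

The square root of a non-negative function of $C^2$-norm $B$ is $O(B^{1/2})$-Lipschitz. So if $h\geq0$, $\|h\|_1=1$, and $\kappa$ is a smooth probability density obtained by rescaling a bump function to radius $r$, then
\begin{equation}\label{sqrt}
(\rho(\kappa)h)^{1/2}\text{ is $O(r^{-n^2})$-Lipschitz.}
\end{equation}

\section{Hecke operators}

The letters $p,q$ denote primes at which $D$ splits, and we identify $\mathcal{O}\otimes\mathbb{Z}_p$ with ${\rm Mat}(n,\mathbb{Z}_p)$. Let $\mathcal{O}(p)$ be the set of elements of $\mathcal O$ of reduced norm $\pm p$. For functions on $\XX$ put
$$T_pf(g)=p^{-(n-1)/2}\sum_{\gamma\in\mathcal{O}^\times\backslash\mathcal{O}(p)}f(\gamma g).$$
The adjoint $T_p^*$ is given by the same formula with $\mathcal{O}(p)^{-1}$. Both operators commute with $\rho$. By Eichler's theorem, $\gamma\mapsto\ker(\gamma\bmod p)$ identifies $\mathcal{O}^\times\backslash\mathcal{O}(p)$ with $\mathbb{P}^{n-1}(\mathbb{F}_p)$. Put $\delta_0=1/(n^2+1)$.

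\begin{lemma}\label{spec}
We have $L^2(\XX)=\mathbb{C}\oplus\bigoplus_\pi H_\pi$, where $\pi$ runs over distinct unitary cuspidal representations of ${\rm GL}_n(\mathbb{A})$ with trivial central character, and $T_p$ acts on $H_\pi$ by $\lambda_\pi(p)$. With $C(\pi)$ the analytic conductor,
\begin{equation}\label{LRS}
\lambda_\pi(p)\ll p^{1/2-\delta_0},\qquad\sum_{P<p\leq4P}|\lambda_\pi(p)|^2\ll P\,\frac{\log(PC(\pi))}{\log P}\quad(P\geq2).
\end{equation}
For large $Q$, the projection of a $B$-Lipschitz function onto the sum of the $H_\pi$ with $C(\pi)>Q$ has norm $O(BQ^{-1/n})$.
\end{lemma}

\textbf{Proof.} By the Jacquet-Langlands correspondence \cite{Ba}, each constituent transfers to a representation $\pi$ in the discrete spectrum of ${\rm GL}_n$, with the same components at all split places. At a ramified prime $v$ the constituent is trivial on $\mathcal{O}_v^\times$, hence an unramified character. So $\pi_v$ is unitary and has the cuspidal support of an unramified twist of the Steinberg representation. It is therefore such a twist or a character. By \cite{MW}, $\pi$ is cuspidal in the first case and one-dimensional in the second. The second case gives the constants, and in the first case the finite conductor is bounded.

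The first bound in \eqref{LRS} is \cite{LRS}. The second follows on taking $u=1/\log P$ in the estimate
$$\sum_p|\lambda_\pi(p)|^2p^{-1-u}\log p\leq1/u+n\log C(\pi)+O(1)$$
of \cite[Section 2]{ST}.

Finally, let $v\in H_\pi$ be an eigenvector of $-\sum X_i^2-\sum Z_j^2$ with eigenvalue $B^2$. Elliptic regularity, applied to the centre of the enveloping algebra, shows that the infinitesimal character of $\pi_\infty$ is $O(1+B)$. Hence $C(\pi)\ll(1+B)^n$, and the last claim follows. \qed

\begin{lemma}\label{few}
Given $\alpha,C>0$, there is $k\geq2$ with the following property. Let $0<\delta<\alpha\delta_0/k$, let $R$ be large, let $P\asymp R^\alpha$, and let $\sum_{P<p\leq2P}|w_p|^2=1$. Then there are $O(R^{3k\delta})$ representations $\pi$ as above with
$$C(\pi)\leq R^C,\qquad\Bigl|\sum_{P<p\leq2P}w_p\lambda_\pi(p)\Bigr|\geq P^{1/2}R^{-\delta}.$$
\end{lemma}

\textbf{Proof.} The large sieve of Thorner and Zaman \cite{TZ} states that for some $B=B(n)$,
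$$\sum_{C(\pi)\leq Q}\Bigl|\sum_{m\leq N}\beta_m\lambda_\pi(m)\Bigr|^2\ll_\varepsilon(NQ)^\varepsilon(N+Q^B)\sum_{m\leq N}|\beta_m|^2.$$
Choose $k>BC/\alpha$ and put $x_p=P^{-1/2}w_p\lambda_\pi(p)$. By \eqref{LRS} we have $\sum|x_p|\ll1$ and $\sum|x_p|^2\ll P^{-2\delta_0}$. The terms of $(\sum x_p)^k$ with a repeated prime therefore contribute $O(P^{-2\delta_0})$. So the remaining terms have sum $\gg R^{-k\delta}$ in absolute value. This sum has the form $\sum\beta_m\lambda_\pi(m)$ with $m\leq(2P)^k$ and $\sum|\beta_m|^2\ll P^{-k}$, and the large sieve gives the claim. \qed

\begin{lemma}\label{density}
If $c=c(n)>0$ is small enough, then
$$\#\{j:\lambda_j\leq T^2,\ F_j\notin\FF(P_0)\}\ll T^dP_0^{-1/2}.$$
\end{lemma}

\textbf{Proof.} Write $T_p^*T_p=c_p+S_p$. Here $1\leq c_p\leq2$, and $S_p$ is $p^{1-n}$ times a non-trivial double coset of degree $O(p^{2n-2})$. Put $\Sigma=\sum_{P<p\leq2P}S_p$. If the inequality \eqref{H} fails for a large $P$, the eigenvalue of $\Sigma^2$ is $\gg(P/\log P)^2$.

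Let $\mathcal M=M_{\epsilon/T}^2$ with a small fixed $\epsilon$. This operator is positive semidefinite, and by \eqref{lip} its eigenvalue is at least $1/2$ when $\lambda_j\leq T^2$. Its kernel is $O(T^d)$ and is supported at distance $O(1/T)$. The identity coset has coefficient $O(P)$ in $\Sigma^2$, so central elements contribute $O(PT^d)$ to the trace of $\Sigma^2\mathcal M$.

The other terms come from $P^{O(1)}$ non-central $\gamma\in\mathcal{O}$ of size $P^{O(1)}$, with coefficients $P^{O(1)}$. For each of them the linear map $Q\mapsto|\det\gamma|^{-2/n}\gamma Q\gamma^\top-Q$ on symmetric matrices has norm at least $P^{-O(1)}$. Hence the points of a bounded fundamental domain that $\gamma$ moves by $O(1/T)$ have volume at most $P^{O(1)}/T$.

The trace is thus $O(PT^d+P^{O(1)}T^{d-1})$. For $P\leq T^{2c}$ there are therefore $O(T^d(\log P)^2/P)$ failures. It remains to sum over $P$. \qed

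\section{Diophantine lemmas}

\begin{lemma}\label{local}
Let $b\in D\setminus\mathbb{Q}$ and $\Lambda=\mathbb{Z}_p^n$. Among the sublattices and superlattices of $\Lambda$ of index $p$, at most $O(p^{n/2-1})$ have the form $\gamma\Lambda$ with $\gamma\in D^\times$ commuting with $b$. The bound is uniform in $b$.
\end{lemma}

\textbf{Proof.} By duality it suffices to count sublattices. Let $\mathfrak{o}$ be the ring of integers of the field $\mathbb{Q}(b)$, and put $\Lambda'=\mathfrak{o}\Lambda$. This is a free $\mathfrak{o}\otimes\mathbb{Z}_p$-module of rank at most $n/2$, so it has $O(p^{n/2-1})$ submodules of index $p$. The lattice $\gamma\Lambda'=\mathfrak{o}\gamma\Lambda$ is one of these. It does not contain $\Lambda$, so $\gamma\Lambda=\Lambda\cap\gamma\Lambda'$ is determined by it. \qed

\begin{lemma}\label{lines}
Let $\mu$ be a measure of total mass $|\mu|$ on a set of elements of $D^\times$ that have height at most $P^B$ in a fixed basis and are units at all primes $q\in(2P,4P]$. Suppose that
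$$\mu\{\gamma:\gamma_0^{-1}\gamma\text{ commutes with }b\}\leq\epsilon$$
for all $\gamma_0$ in the support of $\mu$ and all $b\in D\setminus\mathbb{Q}$. Then the average over $q\in(2P,4P]$ of
$$\max_{\theta,\theta'\in\mathbb{P}^{n-1}(\mathbb{F}_q)}\mu\{\gamma:\gamma\theta=\theta'\}$$
is $\ll_BP^{-\delta_0/2}|\mu|+\epsilon^{\delta_0}|\mu|^{1-\delta_0}$.
\end{lemma}

\textbf{Proof.} Put $N=n^2$. Consider tuples $(\gamma_0,\ldots,\gamma_N)$ with the product measure, and let $\beta_i=\gamma_0^{-1}\gamma_i$. If the $\beta_i$ do not generate $D$ as an algebra, then some $\beta_i$ lies in the proper subalgebra generated by its predecessors. That subalgebra is a division algebra, so its centralizer contains some $b\notin\mathbb{Q}$. Such tuples therefore have mass at most $N\epsilon|\mu|^N$.

For the remaining tuples, the words of length at most $N$ in the $\beta_i$ contain a basis of $D$. Its determinant has height $P^{O_B(1)}$. Hence for all but $O_B(1)$ of our primes $q$ these words span ${\rm Mat}(n,\mathbb{F}_q)$, and the $\beta_i$ fix no common line.

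If $\gamma_i\theta=\theta'$ for all $i$, then all $\beta_i$ fix $\theta$. So the $(N+1)$-st power of the maximum has average $\ll\epsilon|\mu|^N+|\mu|^{N+1}(\log P)/P$. Now apply H\"older's inequality. \qed

\section{A general non-concentration scheme}

\begin{prop}\label{NC}
Let $0<\eta\leq1$ and $C_0\geq1$. There is $\delta_1>0$ with the following property. Let $F\in\FF(P_0)$ and $2\leq R\leq\lambda_F$. Let $f\geq0$ be an $R^{C_0}$-Lipschitz function on $\XX$ with $\|f\|_2=1$ and
\begin{equation}\label{sub}
T_pf\geq|\lambda_F(p)|f\quad\text{for all }p.
\end{equation}
Then $\int_{f\geq R^\eta}f^2\ll_{\eta,C_0}P_0R^{-\delta_1}$.
\end{prop}

\textbf{Proof.} If not, there is a sequence of examples with $R\to\infty$ and $P_0=R^{o(1)}$ for which the integral is $R^{-o(1)}$. Fix $0<\alpha<\min(c,\eta/(10n))$, and let $P\asymp R^\alpha$ be a power of two. We use primes $p\in(P,2P]$ and $q\in(2P,4P]$. We shall also fix a large even integer $L$, and then a small $\delta>0$. Implied constants may depend on all fixed parameters.

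\emph{Step 1: the amplifier.} Let $w_p\geq0$ be proportional to $|\lambda_F(p)|$, with $\sum w_p^2=1$. Put
$$W=\sum_pW_p,\qquad W_p=P^{-1/2}w_p(T_p+T_p^*).$$
The operator $W$ is self-adjoint and preserves positivity. By \eqref{H} and \eqref{sub} we have $Wf\geq f/\log P$. By \eqref{LRS}, its eigenvalue $W(\pi)$ on $H_\pi$ is $O(1)$ whenever $C(\pi)\leq R^{O(1)}$.

Let $f_1=(f-R^{\eta/2})_+$ and $U=Wf_1+W^2f_1\geq0$. Then $\|f_1\|_1\leq R^{-\eta/2}$ and $\langle f_1,f\rangle\geq R^{-o(1)}$. Therefore
\begin{equation}\label{bias}
\langle WU,U\rangle\geq\|W^2f_1\|_2^2\geq\langle f_1,W^2f\rangle^2\geq R^{-o(1)}.
\end{equation}
Choose $C$ so that the part of $f_1$ with $C(\pi)>R^C$ has norm $O(1/R)$. This part and the constant part remain $O(R^{-\eta/3})$ after up to three applications of $W$ or $T_q$. In particular $\|U\|_2,\|WU\|_2\ll1$.

Let $\mathcal Y$ be the set of points within three Hecke steps, at primes $p$ or $q$, of the support of $f_1$. Since $f$ is Lipschitz, the $R^{-C_0}$-neighbourhood of $\mathcal Y$ has volume $\ll P^{3n}R^{-\eta}\ll P^{-7n}$. Put $\widetilde W=1_{\mathcal Y}W1_{\mathcal Y}$ and $\widetilde W_p=1_{\mathcal Y}W_p1_{\mathcal Y}$. We claim that
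\begin{equation}\label{norms}
\|\widetilde W\|\ll1,\qquad\|\widetilde W_p\|\ll w_pP^{-\delta_0}.
\end{equation}
The second bound follows from the first part of \eqref{LRS}, because the constants contribute negligibly on so small a set. For the first bound, let $u\geq0$ be a unit vector supported on $\mathcal Y$. Let $u^\flat=(\rho(\kappa)u^2)^{1/2}$, with $\kappa$ of radius $R^{-C_0}$. The Cauchy-Schwarz inequality gives $\langle Wu,u\rangle\leq\langle Wu^\flat,u^\flat\rangle$. The right side is $O(1)$ by \eqref{sqrt} and Lemma \ref{spec}, since $u^\flat$ also has small support.

\emph{Step 2: a common majorant.} Let $\mathcal{E}$ be the set of $\pi$ with $C(\pi)\leq R^C$ and $|W(\pi)|\geq2R^{-\delta}$. By Lemma \ref{few} we have $\#\mathcal{E}\ll R^{3k\delta}$, where $k$ does not depend on $\delta$. Write
$$U=\sum_{\pi\in\mathcal{E}}U_\pi+U',\qquad S=\Bigl(\sum_{\pi\in\mathcal{E}}|U_\pi|^2\Bigr)^{1/2},$$
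where $U_\pi$ is the projection onto $H_\pi$. Then $\|S\|_2\ll1$.

By \eqref{LRS}, the average over $q$ of $\sum_{\pi\in\mathcal{E}}|\lambda_\pi(q)|^2$ is $O(R^{3k\delta}\log P)$. Similarly, by the definition of $U$, the average of $\|T_qU'\|_2^2$ is $O(R^{-2\delta}\log P)$. So at least half of the primes $q$ satisfy
\begin{equation}\label{good}
|T_q(U-U')|\leq R^{2k\delta}S\ \text{ pointwise},\qquad\|T_qU'\|_2\leq R^{-\delta/2}.
\end{equation}
We call these primes good. The point is that $S$ does not depend on $q$.

\emph{Step 3: lines modulo $q$.} Consider functions $\Phi$ on $G\times\mathbb{P}^{n-1}(\mathbb{F}_q)$ with $\Phi(\gamma g,\gamma\theta)=\Phi(g,\theta)$ for $\gamma\in\Gamma$, and with norm $\|\Phi\|^2=\int_{\XX}\sum_\theta|\Phi(g,\theta)|^2dg$. The operators $T_p$ and $T_p^*$ act on them through the diagonal action of $D^\times$. Put
$$\Phi_q(g,\theta)=q^{-(n-1)/2}U(\gamma_\theta g),$$
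where $\gamma_\theta\in\mathcal{O}(q)$ has kernel $\theta$. The map $U\mapsto\Phi_q$ commutes with $W$ and multiplies inner products by a constant in $[1,2]$. Moreover $\sum_\theta\Phi_q(g,\theta)=T_qU(g)$.

Partition $\XX$ into $R^{O(1)}$ cells $\sigma$ of diameter at most $R^{-C_0-2}$ and volume at least $R^{-O(1)}$, the exponents depending only on $n$ and $C_0$. Lift the cells so that they form a bounded fundamental domain $\Omega$. Let $S_\sigma$ be the root mean square of $S$ on $\sigma$. For $g\in\sigma$ put $\Psi_q(g,\theta)=\inf_{g'\in\sigma}\Phi_q(g',\theta)$, provided these values satisfy
\begin{equation}\label{ell1}
\sum_\theta\Psi_q(g,\theta)\leq2R^{2k\delta}S_\sigma,
\end{equation}
and put $\Psi_q=0$ on $\sigma$ otherwise.

Let $q$ be good. On a discarded cell, \eqref{good} gives $\|T_qU\|_{L^2(\sigma)}\leq2\|T_qU'\|_{L^2(\sigma)}$. On the other cells we use the Lipschitz bound for $U$. Thus $0\leq\Psi_q\leq\Phi_q$ and $\|\Phi_q-\Psi_q\|\ll R^{-\delta/2}$. Both functions are supported over $\mathcal Y$. By positivity and \eqref{bias},
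$$\langle\widetilde W\Psi_q,\Psi_q\rangle\geq\langle W\Phi_q,\Phi_q\rangle-2\|W\Phi_q\|\,\|\Phi_q-\Psi_q\|\geq R^{-o(1)}.$$
Since $L$ is even, the spectral theorem and Jensen's inequality give
\begin{equation}\label{lower}
\langle\widetilde W^L\Psi_q,\Psi_q\rangle\geq R^{-o(1)}.
\end{equation}

\emph{Step 4: long paths.} Expand $\widetilde W^L$ as a sum over paths with primes $p_1,\ldots,p_L$. All weights are non-negative. By \eqref{norms} and \eqref{ell1}, the paths with a repeated prime contribute $O(R^{4k\delta}P^{-2\delta_0})$ to \eqref{lower}.

Any other path from $g\in\Omega$ ends at a point $\gamma g\in\Omega$, where $\gamma\in D^\times$ has height $P^{O(L)}$. The lattice $\gamma^{-1}\mathbb{Z}_{p_i}^n$ is a sublattice or superlattice of $\mathbb{Z}_{p_i}^n$ of index $p_i$. Given $g$ and the ordered primes, these $L$ lattices determine the path. Its weight is at most $\prod_iP^{-n/2}w_{p_i}$.

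Let $\mu_{\sigma,\sigma'}(\gamma)$ be the total weight of the paths with element $\gamma$, integrated over those $g\in\sigma$ with $\gamma g\in\sigma'$. These measures do not depend on $q$. By \eqref{norms},
\begin{equation}\label{mass}
|\mu_{\sigma,\sigma'}|\ll1,\qquad\sum_{\sigma,\sigma'}S_\sigma S_{\sigma'}|\mu_{\sigma,\sigma'}|\ll1.
\end{equation}

We check that Lemma \ref{lines} applies with $\epsilon\ll P^{-\delta_0L/(2n)}$. Fix $\gamma_0$ and $b$, and let $\mathcal Z$ be the set of the $L$ primes occurring in $\gamma_0$. By \eqref{norms}, the paths with more than $L/(2n)$ primes in $\mathcal Z$ have total weight $O(P^{-\delta_0L/(2n)})$. Among the other paths we count those for which $\gamma_0^{-1}\gamma$ commutes with $b$. At a prime $p\notin\mathcal Z$ the element $\gamma_0$ is a unit, so Lemma \ref{local} leaves $O(P^{n/2-1})$ lattices. Since $\sum w_p\leq P^{1/2}$, such a step contributes a factor $O(P^{-1/2})$. A step at a prime in $\mathcal Z$ contributes $O(P^{(n-1)/2})$. The product of all factors is $O(P^{-L/4})$, which suffices.

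Now average \eqref{lower} over the good primes. As $\Psi_q$ is constant on cells, Lemma \ref{lines} together with \eqref{ell1} and \eqref{mass} yields
$$R^{-o(1)}\ll R^{4k\delta}\bigl(P^{-\delta_0/2}+R^{C'}P^{-\delta_0^2L/(2n)}\bigr),$$
where $C'$ depends only on $n$ and $C_0$. This is impossible if $L$ is large and $\delta$ is small. \qed

\section{Wave packets}

Fix a real radial function $\chi\in C_c^\infty(\pp)$ with $\|\chi\|_2=1$, and put $\chi_\ell(Y)=\ell^{-d/2}\chi(Y/\ell)$. For $1\leq\ell\leq T^{1/4}$ and $\xi\in\pp$ define
$$F_{\ell,\xi}(g)=\int_\pp\chi_\ell(Y)e^{-i\langle\xi,Y\rangle}F(ge^{Y/T})\,dY,$$
$$h_\ell(g,\xi)=|F_{\ell,\xi}(g)|^2,\qquad m_\ell(\xi)=\int_\XX h_\ell(g,\xi)\,dg.$$
Each $F_{\ell,\xi}$ has the same Hecke and Casimir eigenvalues as $F$. We normalize $d\xi$ so that the Fourier transform is unitary. Then $m_\ell$ is a $K$-invariant probability density. Norms of functions of $(g,\xi)$ are taken in both variables. We also allow $\ell=0$, in which case the $\xi$-space is a single point, $h_0=|F|^2$ and $m_0=1$.

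\begin{lemma}\label{transport}
Let $1\leq\ell\leq T^{1/4}$. Then $\|Z_jh_\ell\|_1\ll\ell$ and $\int(|\xi|^2-1)^2m_\ell(\xi)\,d\xi\ll\ell^{-2}$. With $\xi$ acting as a vector field in $g$, we have
\begin{equation}\label{cont}
\xi h_\ell=\sum_iX_iJ_i+\sum_jZ_jJ_j',\qquad\|J_i\|_1,\ \|J_j'\|_1\ll1/\ell.
\end{equation}
For $1\leq\ell_0\leq\ell$ and $\Theta=|\widehat\chi_{\ell_0}|^2$ we have, with an error $O(\ell_0/\ell)$ in $L^1(dg\,d\xi_0)$,
\begin{equation}\label{refine}
\int\chi_\ell(Y)^2h_{\ell_0}(ge^{Y/T},\xi_0)\,dY\approx\int\Theta(\xi_0-\xi)h_\ell(g,\xi)\,d\xi.
\end{equation}
For $\ell_0=0$ this holds exactly, with $\Theta=1$.
\end{lemma}

\textbf{Proof.} Up to errors $O(|Y|)$ in $L^2(\XX)$, we have $X_i\rho(e^{Y/T})F=T\partial_{Y_i}\rho(e^{Y/T})F$ and $Z_j\rho(e^{Y/T})F=0$. Write $v=F_{\ell,\xi}$. Integration by parts, \eqref{helm} and Plancherel's theorem give, in $L^2(dg\,d\xi)$,
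$$X_iv=iT\xi_iv+O(T/\ell),\qquad Z_jv=O(\ell),\qquad(|\xi|^2-1)v=O(1/\ell).$$
This proves the first two claims. The Casimir eigenvalue of $v$ is real, so
$$\sum_iX_i\,\Im(\bar vX_iv)=\sum_jZ_j\,\Im(\bar vZ_jv),$$
and \eqref{cont} follows after division by $T$.

The left side of \eqref{refine} is the square of the $L^2(d\xi)$-norm of
$$\iint\chi_\ell(Y)\chi_{\ell_0}(Y')e^{-i\langle\xi,Y\rangle-i\langle\xi_0,Y'\rangle}F(ge^{Y/T}e^{Y'/T})\,dY\,dY'.$$
Replace $e^{Y/T}e^{Y'/T}$ by $e^{(Y+Y')/T}$, and $\chi_\ell(Y)$ by $\chi_\ell(Y+Y')$. By \eqref{lip} and Plancherel's theorem this costs $O(\ell\ell_0/T+\ell_0/\ell)$ in $L^2(dg\,d\xi\,d\xi_0)$. The result is $\widehat\chi_{\ell_0}(\xi_0-\xi)F_{\ell,\xi}(g)$. \qed

\medskip

Fix smooth, radial, compactly supported probability densities $\omega$ on $\pp$ and $\omega'$ on $\kk$, with $\omega(0)>0$. Put
$$A_r=\int_\pp\rho(e^{rY})\omega(Y)\,dY,\qquad B_r=\int_\kk\rho(e^{rZ})\omega'(Z)\,dZ.$$
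By Lemma \ref{transport},
\begin{equation}\label{Br}
\|B_rh_\ell-h_\ell\|_1\ll r\ell.
\end{equation}
For small $r$, the function $f=(A_rB_rh_\ell(\cdot,\xi)/m_\ell(\xi))^{1/2}$ satisfies \eqref{sqrt}. It also satisfies \eqref{sub}, by Minkowski's inequality. So Proposition \ref{NC} shows that for every $\eta>0$ there is $\delta(\eta)>0$ with
\begin{equation}\label{coarse}
\|(A_rB_rh_\ell-r^{-\eta}m_\ell)_+\|_1\ll_\eta P_0r^{\delta(\eta)}\qquad(1/T\leq r\leq1).
\end{equation}

The group ${\rm SO}(n)$ acts irreducibly on $\pp$. So for unit vectors $\xi,\zeta\in\pp$, the function $k\mapsto\langle k\xi k^{-1},\zeta\rangle$ on ${\rm SO}(n)$ is a quadratic polynomial of $L^2$-norm $\asymp1$. By Remez's inequality there is $0<c_1\leq1$ such that it has absolute value at most $u$ only on a set of measure $O(u^{c_1})$. We put
$$\eta_0=c_1/8,\qquad E(\ell)=\|(h_\ell-\ell^{\eta_0}m_\ell)_+\|_1.$$

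\begin{lemma}\label{average}
Let $2\leq\ell\leq T^{1/4}$ and $\ell^2/T\leq r\leq\ell^{-2}$. For $\ell_0=0$ or $1\leq\ell_0\leq\ell$ we have
$$\|(A_r-A_{2r})h_{\ell_0}\|_1\ll E(\ell)+(1+\ell_0)^d\ell^{-\eta_0}.$$
\end{lemma}

\textbf{Proof.} We may assume that $\ell$ is large. By \eqref{Br} we can replace the operator by $(A_r-A_{2r})B_r=\rho(\kappa)$. In the coordinates $r^{-1}\log$ on $G$, the signed measure $\kappa$ has the smooth density $\omega_1(Y)\omega'(Z)+O(r)$, where $\omega_1=\omega-2^{-d}\omega(\cdot/2)$ has integral $0$. In particular, $\rho(\kappa)$ composed with a unit vector field has norm $O(1/r)$ on $L^1$.

At the cost $O(\ell/(rT))$ we may therefore replace $h_{\ell_0}$ by the left side of \eqref{refine}, and then by the right side. At the cost $O(\ell^{-2})$ we restrict to $1/2\leq|\xi|\leq2$. Let $t=\ell^{1/2}$, and let $\nu_\xi$ be the uniform probability measure on $\{e^{ur\xi}:0\leq u\leq t\}$. Integrating \eqref{cont} along this segment gives
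$$\|\rho(\kappa*\nu_\xi)h_\ell-\rho(\kappa)h_\ell\|_1\ll t/\ell.$$
Finally, at the cost $O(E(\ell))$ we replace $h_\ell$ by $h'=\min(h_\ell,\ell^{\eta_0}m_\ell)$.

For fixed $\xi_0$, duality and the Cauchy-Schwarz inequality give
\begin{equation}\label{TT}
\Bigl\|\int\Theta(\xi_0-\xi)\rho(\kappa*\nu_\xi)h'(\cdot,\xi)\,d\xi\Bigr\|_{L^2(\XX)}\leq\ell^{\eta_0}\|\rho(\kappa')\|^{1/2}\sup_{|\xi|\leq2}\Theta(\xi_0-\xi).
\end{equation}
Here $\kappa'=\int m_\ell(\xi)\,\kappa*\nu_\xi*\check\nu_\xi*\check\kappa\,d\xi$, and the check denotes inversion.

In our coordinates, on a ball of radius $O(t)$, the group law is addition up to $O(rt^2)$ in $C^1$. So up to $O(rt^2)$ in total variation, $\kappa'$ equals the corresponding Euclidean convolution $\kappa''$. At a frequency with $\pp$-component $\zeta$, the Fourier transform of $\kappa''$ is
$$\ll\min(1,|\zeta|^2)\int_{1/2\leq|\xi|\leq2}m_\ell(\xi)\min\bigl(1,|t\langle\xi,\zeta\rangle|^{-2}\bigr)\,d\xi\ll t^{-c_1},$$
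by the $K$-invariance of $m_\ell$.

To transfer this bound to $\XX$, let $b\in L^2(\XX)$, and let $H\in\mathfrak{g}$ with $|H|\leq t$. Up to $O(rt^2\|b\|_2)$ in $L^2(dg)$ we have
$$(\rho(\kappa')b)(ge^{rH})=\int b(ge^{r(H+H')})\,d\kappa''(H').$$
Average the square over $H$, and apply Plancherel's theorem to $b(ge^{r\,\cdot})$ cut off to a ball of radius $O(t)$. This gives $\|\rho(\kappa')\|\ll t^{-c_1}+rt^2\ll\ell^{-4\eta_0}$.

The supremum in \eqref{TT} has integral $O((1+\ell_0)^d)$ over $\xi_0$. The lemma follows. \qed

\begin{lemma}\label{dec}
Let $2\leq R\leq T^{1/10}$, and let $\ell_0=0$ or $1\leq\ell_0\leq R$. For $V\geq1$ we have
$$\|(h_{\ell_0}-V^2m_{\ell_0})_+\|_1\ll_\varepsilon\|(A_{R/T}h_{\ell_0}-Vm_{\ell_0})_+\|_1+R^\varepsilon V^{-2/(d+1)}+R^{-4}.$$
\end{lemma}

\textbf{Proof.} Let $\mathcal B\subset\pp$ be the ball of radius $R^2$ about $0$. We use the following theorem of \cite{CIW}: for every weight $w\geq0$ and every function $\varphi$ on the unit sphere,
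$$\int_{\mathcal B}|\widehat{\varphi\,d\sigma}|^2w\ll_\varepsilon R^\varepsilon\sup_{\mathcal T}\Bigl(\int_{\mathcal T}w^{(d+1)/2}\Bigr)^{2/(d+1)}\|\varphi\|_2^2,$$
where $\mathcal T$ runs over tubes of radius $R$ and length $R^2$. If $w$ is the indicator function of a set $\mathcal Z\subset\mathcal B$ that has density $O(1/V)$ in every cube of side $R$, the right side is $\ll R^{2+\varepsilon}V^{-2/(d+1)}\|\varphi\|_2^2$.

For a smooth function $u$ on $\pp$ put
$$\mathcal N^2=\int_{2\mathcal B}\bigl(|u|^2+|\nabla u|^2+R^4|(\Delta+1)u|^2\bigr).$$
Let $u_1$ be $u$ times a smooth cutoff that equals $1$ on $\mathcal B$ and is supported in $2\mathcal B$. Then $(1+R^2||\zeta|-1|)\widehat u_1(\zeta)$ has $L^2$-norm $O(\mathcal N)$. Frequencies with $||\zeta|-1|>1/2$ thus contribute $O(R^{-2}\mathcal N)$ to $\|u_1\|_2$. For the other frequencies we apply the theorem on each sphere, and the Cauchy-Schwarz inequality in the radius. We obtain
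\begin{equation}\label{sparse}
\int_{\mathcal Z}|u|^2\ll(R^\varepsilon V^{-2/(d+1)}+R^{-4})\mathcal N^2.
\end{equation}

Let $\omega_R=R^{-d}\omega(\cdot/R)$ and $H>0$. Cover $\mathcal B$ by disjoint cubes whose side is a small multiple of $R$. On each cube, $\omega_R*|u|^2$ is at least a fixed constant $c_2>0$ times the mean of $|u|^2$ over the cube. If this mean exceeds $2H/c_2$, the integral of $|u|^2$ over the cube is bounded by a constant times that of $(\omega_R*|u|^2-H)_+$. In every other cube, the set where $|u|^2>VH$ has density $O(1/V)$, and \eqref{sparse} applies to the union of these sets. Hence
\begin{equation}\label{euclid}
\int_{\mathcal B}(|u|^2-VH)_+\ll\int_{2\mathcal B}(\omega_R*|u|^2-H)_++(R^\varepsilon V^{-2/(d+1)}+R^{-4})\mathcal N^2.
\end{equation}

We apply this with $H=Vm_{\ell_0}(\xi)$ and
$$u(Y)=\int\chi_{\ell_0}(Y')e^{-i\langle\xi,Y'\rangle}F(ge^{(Y+Y')/T})\,dY',$$
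or with $u(Y)=F(ge^{Y/T})$ if $\ell_0=0$. By \eqref{helm} and Plancherel's theorem, $\iint\mathcal N^2\,dg\,d\xi\ll\vol(\mathcal B)$. By \eqref{lip}, for $|Y|,|Y_1|\ll R^2$ we have
$$|u(Y+Y_1)|^2=h_{\ell_0}(ge^{Y/T}e^{Y_1/T},\xi)+O(R^4/T)\quad\text{in }L^1(dg\,d\xi).$$
Integrate \eqref{euclid} over $g$ and $\xi$, and divide by $\vol(\mathcal B)$. \qed

\section{Multiscale analysis}

We now prove Theorem \ref{thm2}. Throughout, $\ell$ and $\ell'$ run over the powers of two in $[2,T^{1/4}]$. The value of $\delta>0$ may decrease from line to line.

\emph{The recursion.} We claim that for $\ell_0\in\{0,\ell\}$,
\begin{equation}\label{rec}
\|(h_{\ell_0}-\ell^{\eta_0}m_{\ell_0})_+\|_1\ll P_0\ell^{-\delta}+\sum_{\ell'\geq\ell^2}E(\ell').
\end{equation}
Put $N=2(d+1)/\eta_0$ and $R=\ell^N$.

Suppose first that $R>T^{1/10}$. The $\xi$ with $|\xi|>2$ or $m_{\ell_0}(\xi)<1/T$ carry mass $O(\ell^{-2})$. For the other $\xi$, the function $(h_{\ell_0}/m_{\ell_0})^{1/2}$ is $T^{O(1)}$-Lipschitz and satisfies \eqref{sub}. So \eqref{rec} follows from Proposition \ref{NC}, applied with $T$ in place of $R$.

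Suppose now that $R\leq T^{1/10}$. By Lemma \ref{dec} with $V=\ell^{\eta_0/2}$ and small $\varepsilon$, it suffices to bound $\|(A_{R/T}h_{\ell_0}-Vm_{\ell_0})_+\|_1$. Starting from $r=R/T$, double $r$ until it reaches a value $r_1\in(1/(2R),1/R]$. At each step apply Lemma \ref{average} with the largest $\ell'\leq\min(1/r,rT)^{1/2}$. Each $\ell'$ occurs $O(1)$ times, and $\ell'\geq R^{1/2}/2\geq\ell^2$. Thus
$$\|(A_{R/T}-A_{r_1})h_{\ell_0}\|_1\ll\sum_{\ell'\geq\ell^2}E(\ell')+\ell^dR^{-\eta_0/2},$$
and the last term is $1/\ell$. By \eqref{Br} and \eqref{coarse} we have $\|(A_{r_1}h_{\ell_0}-Vm_{\ell_0})_+\|_1\ll P_0\ell^{-\delta}$. This proves \eqref{rec}.

Let $E^*=\max_\ell\ell^\delta E(\ell)$. Then \eqref{rec} gives $\ell^\delta E(\ell)\ll P_0+\ell^{-\delta}E^*$. Since $E(\ell)\leq1$ for the finitely many small $\ell$, we conclude that $E^*\ll P_0$, that is,
\begin{equation}\label{Ebound}
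E(\ell)\ll P_0\ell^{-\delta}.
\end{equation}

\emph{The $L^s$-norm.} Insert \eqref{Ebound} into \eqref{rec} with $\ell_0=0$. Since $\|F\|_\infty\leq T^{O(1)}$, we obtain
$$\int_X(|F|^2-V)_+\ll P_0V^{-\delta}\qquad\text{for all }V\geq1.$$
Multiplying by $V^{s/2-2}$ and integrating over $V$ gives \eqref{Ls} with $s=2+\delta$.

\emph{Fixed scales.} Let $F$ run through a sequence in $\FF(P_0)$ with $T\to\infty$ and $P_0$ fixed. We show that $|F|^2\to1$ weakly. Take $\ell\asymp T^{1/4}$, and pass to a subsequence along which $h_\ell\,dg\,d\xi$ converges to a measure $\int\mu_\xi\,dm(\xi)$. By Lemma \ref{transport}, $m$ is a probability measure on the unit sphere, and almost every $\mu_\xi$ is a probability measure on $\XX$ invariant under $e^\xi$. The limit of $|F|^2dg$ is the average of the $\mu_\xi$, so it suffices to show that almost every $\mu_\xi$ is Haar measure.

By lower semicontinuity, \eqref{coarse} persists in the limit. Summing it over $r=2^{-j}$, we find for almost every $\xi$ and every $\eta>0$ that
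\begin{equation}\label{dim}
\mu_\xi(\mathcal Z)\leq r^{-\eta}\vol(\mathcal Z^{r})+o(1)\qquad(j\to\infty).
\end{equation}
This is uniform in the Borel set $\mathcal Z$, and $\mathcal Z^r$ denotes its $O(r)$-neighbourhood.

Let $\mathfrak h$ be the entropy of Haar measure for $e^\xi$. A Bowen ball of length $M$ has volume $O(e^{-\mathfrak hM})$. So does its $e^{-CM}$-neighbourhood, for a suitable constant $C$. Suppose that a positive proportion of the ergodic components of $\mu_\xi$ had entropy below $\mathfrak h-2\beta$, with $\beta>0$. By \cite{BK}, for all large $M$ a set of $\mu_\xi$-measure $\gg1$ would then be covered by $e^{(\mathfrak h-\beta)M}$ Bowen balls. This contradicts \eqref{dim} when $\eta<\beta/C$. So $\mu_\xi$ has entropy at least $\mathfrak h$. The horospherical subgroups of $e^\xi$ generate the identity component of $G$, so Haar measure is the unique measure of maximal entropy \cite[Section 7]{EL}. Hence $\mu_\xi$ is Haar measure.

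\emph{The Planck scale.} Let $1/T\leq r\leq1$, where we may assume that $rT$ is large. Put $r_0=(r/T)^{1/2}$. On $L^1(X)$ the operator $M_r-M_rA_{r_0}$ has norm $O(r_0/r)$, so
$$\|M_r(|F|^2)-1\|_1\leq\|A_{r_0}h_0-1\|_1+O((rT)^{-1/2}).$$
Fix a small $\epsilon>0$, and double $r_0$ until it reaches a value $r_1\in(\epsilon,2\epsilon]$. Lemma \ref{average} and \eqref{Ebound} give
$$\|(A_{r_0}-A_{r_1})h_0\|_1\ll P_0\bigl((rT)^{-\delta}+\epsilon^\delta\bigr).$$
By the weak convergence just proved, $A_{r_1}h_0\to1$ uniformly as $T\to\infty$. Letting $\epsilon\to0$ gives \eqref{planck}. This completes the proof of Theorem \ref{thm2}. \qed

\medskip

\textbf{Proof of Theorem \ref{thm1}.} Let $\epsilon>0$. By \eqref{planck} and Lemma \ref{density}, the indices for which the integral in (a) exceeds $\epsilon$ have upper density $O(P_0^{-1/2})$ for every $P_0$. They therefore have density zero, and a diagonal argument gives (a). For (b), combine \eqref{Ls} with Lemma \ref{density}, taking $P_0$ to be a small multiple of $V^s$. \qed

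\end{document}
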